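\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\rmH}{\mathrm{H}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Finitely generated absolute Galois groups]{Finite symbols, the Hasse principle,\\ and finitely generated absolute Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

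\begin{abstract}
Let $F$ be an arbitrary field whose absolute Galois group is finitely generated, or just small.
We prove that, for every prime $p\neq\chr F$, the field $F$ carries finitely many canonical valuations and orderings such that the cohomology of every $p$-primary Galois module is, in degrees $\geq2$, the direct sum of the local cohomology groups.
We then describe the finitely generated prosolvable absolute Galois groups: modulo the inertia group of a henselian valuation, such a group is a retract of a free profinite product of a free profinite group and of pro-$p$ groups of elementary type, for a single prime $p$.
In particular, it is finitely presented.
The valuations are produced by a classification, over any field, of the Steinberg symbols whose radical has finite index.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G_F$ denote the absolute Galois group of a field $F$, and $G_F(p)$ its maximal pro-$p$ quotient.
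By work of S.~Blumer, C.~Quadrelli and Th.~Weigel \cite{BQW,Q}, an oriented right-angled Artin pro-$p$ group has the form $G_F(p)$, with $F$ containing a primitive $p$-th root of unity, exactly when its digraph is built by disjoint unions and cones, and also exactly when it is Frattini-resistant.
Both operations have an arithmetic meaning: cones come from henselian valuations, and disjoint unions from independent valuations.
Behind these results lies the question whether valuations and orderings account for the structure of {\sl every} finitely generated Galois group.
We study this question for the whole profinite group $G_F$, with no assumption on roots of unity.

By a {\sl place} of $F$ we mean a non-trivial Krull valuation or an ordering.
For a place $v$ we write $F_v$ for a henselization, respectively a real closure, and $D_v=G_{F_v}\subseteq G_F$ for the decomposition group.
Given a prime $p$, a {\sl $p$-place} of $F$ is
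\begin{itemize}
 \item[(a)] a valuation whose value group is not $p$-divisible, while all its proper coarsenings have $p$-divisible value group; or,
 \item[(b)] if $p=2$, an ordering whose natural valuation (the one whose ring is the convex hull of $\Z$) has $2$-divisible value group.
\end{itemize}
We call $F$ {\sl $p$-small} if $\chr F\neq p$ and $L^\times/L^{\times p}$ is finite for every finite separable extension $L/F$.
This holds for all $p\neq\chr F$ if $G_F$ is {\sl small}, i.e., has finitely many open subgroups of each index (Serre's condition (F), cf. \cite[Ch.~III, \S~4]{serre}). In particular it holds if $G_F$ is finitely generated.

\begin{thm}\label{thm:hasse}
Let $F$ be a $p$-small field.
Then $F$ has at most $\dim_{\F_p}F^\times/F^{\times p}$ distinct $p$-places, and for every discrete $p$-primary $G_F$-module $M$ the restriction map
\[
 \rmH^n(F,M)\longrightarrow\bigoplus_{v\ p\text{-place}}\rmH^n(F_v,M)
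\]
is surjective for $n=1$ and bijective for every $n\geq2$.
\end{thm}

No valuation on $F$ is assumed to exist.
Each $p$-place is an ordering, or is $p$-adic (Lemma~\ref{lem:places}), or has a $p$-small residue field with fewer $p$-th power classes than $F$.
So Theorem~\ref{thm:hasse} reduces the $p$-primary cohomology of $F$, in finitely many steps, to that of $\R$, of $p$-adic fields, and of fields of cohomological dimension $\leq 1$ at $p$.

\begin{cor}\label{cor:cd}
Let $F$ be a field.
\begin{itemize}
 \item[(i)] If $G_F$ is generated by $d$ elements, then $\cd G_{F(\sqrt{-1})}\leq d+1$. This is sharp for every $d\geq2$.
 \item[(ii)] If $G_F$ is small, then it is projective, or it contains an involution, or it contains a subgroup $\Z_\ell\rtimes\Z_\ell$ for some prime $\ell$.
\end{itemize}
\end{cor}

For prosolvable groups we pass from the cohomology to the group itself.
An oriented pro-$p$ group $(G,\theta)$, where $\theta\colon G\to1+p\Z_p$, is said to be of {\sl tame elementary type} if it is obtained from the trivial group, the pairs $(\Z_p,\theta)$ and, for $p=2$, the pair $(\Z/2,\theta)$ with $\theta\neq1$, by finitely many free pro-$p$ products and extensions $G\mapsto\Z_p(\theta)\rtimes G$.
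For odd $p$ these are the groups attached in \cite{BQW,Q} to digraphs of elementary type, except that the exponent may vary with the special vertex.

\begin{thm}\label{thm:solv}
Let $F$ be a field such that $G_F$ is prosolvable and generated by $d$ elements.
Then there are a (possibly trivial) henselian valuation on $F$ with residue field $k$, a prime $p$, and pro-$p$ groups $D_1,\ldots,D_r$ of tame elementary type, $r\geq0$, such that $G_k$ is a retract of the free profinite product
\begin{equation}\label{eq:freeprod}
 D_1\ast\cdots\ast D_r\ast\hat F_d,
\end{equation}
where $\hat F_d$ is the free profinite group of rank $d$.
Conversely, every closed subgroup of a group of the form \eqref{eq:freeprod} is an absolute Galois group.
\end{thm}

The kernel of $G_F\to G_k$ is the inertia group, to which classical ramification theory applies.
Note that $\cd_\ell G_k\leq1$ for all $\ell\neq p$.
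Thus, if $G_F$ is finitely generated, prosolvable, and of cohomological dimension $\geq2$ at two primes, then $F$ has a non-trivial henselian valuation.

\begin{cor}\label{cor:fp}
Every finitely generated prosolvable closed subgroup of an absolute Galois group is finitely presented as a profinite group.
\end{cor}

The valuations in Theorem~\ref{thm:hasse} come from a result on arbitrary fields, Theorem~\ref{thm:symbols}.
It says that a Steinberg symbol whose radical has finite index is an orthogonal sum of symbols of tame type and of symbols lifted from local fields.

Let us recall the closest earlier work.
J.~Koenigsmann determined the solvable absolute Galois groups \cite{Ko01}.
For maximal pro-$p$ Galois groups, I.~Efrat's arithmetical elementary type conjecture predicts a decomposition into local factors.
It was established for algebraic extensions of fields for which a Hasse principle is known beforehand, such as global fields (see \cite[\S~1.3]{Ef25}); cf. Remark~\ref{rem:efrat}.
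Over general fields, valuations have been constructed from rigid elements or commuting pairs \cite{ware,AEJ,Ko95,BT}, from Milnor $K$-graphs of large diameter \cite{ERS}, and for Demushkin groups of rank~$3$ \cite{KS,MTT}.
Each of these constructions needs a symbol of a special shape, whereas ours needs only finiteness.

We borrow several ideas.
Invariant means were applied to multiplicative subgroups of finite index by V.~Bergelson and D.~Shapiro \cite{BS}.
Constructing a field topology through its infinitesimals is a technique of \cite{PZ} and of W.~Johnson \cite{johnson}.
Lemma~\ref{lem:places}(ii) is a form of a lemma of F.~Pop \cite{pop88}, and the restriction to a single prime in Theorem~\ref{thm:solv} parallels his theorem on prosolvable subgroups of free products \cite{pop95}.
For groups which are not prosolvable we obtain the cohomology but not the group structure; see \S~\ref{sec:beyond}.


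\section{Finite symbols and V-topologies}\label{sec:top}

\subsection{Symbols}

Let $F$ be any field and $A$ an additive abelian group.
A {\sl symbol} on $F$ is a bimultiplicative map $\omega\colon F^\times\times F^\times\to A$ such that $\omega(x,1-x)=0$ for $x\neq0,1$.
One has $\omega(x,-x)=0$ and $\omega(x,y)=-\omega(y,x)$, and every symbol on a finite field is zero (cf. \cite{milnor}).
The {\sl radical} of $\omega$ is $T=\{x\mid\omega(x,F^\times)=0\}$.
We call $\omega$ {\sl finite} if $V=F^\times/T$ is finite.

We write $V$ additively, denote the projection by $c\colon F^\times\to V$, and regard $\omega$ also as a non-degenerate form on $V$.
For distinct $x,y\in F^\times$ the relation $\omega(y/x,1-y/x)=0$ reads
\begin{equation}\label{eq:triangle}
 \omega\bigl(c(y)-c(x),\;c(x-y)-c(x)\bigr)=0.
\end{equation}

If $V=V_1\oplus V_2$ is an orthogonal decomposition with projections $\pi_i$, then $\omega=\omega_1+\omega_2$, where $\omega_i(x,y)=\omega(\pi_ic(x),\pi_ic(y))$.
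If one of the $\omega_i$ is a symbol, so is the other.
A non-zero finite symbol is {\sl indecomposable} if this never happens with $V_1,V_2\neq0$.
By induction on $|V|$, every finite symbol is a finite orthogonal sum of indecomposable ones.

\subsection{Large elements}

Fix a non-zero finite symbol $\omega$, so that $F$ is infinite.
For $S\subseteq F$, say that $z$ is {\sl $S$-large} if $z\notin S\cup\{0\}$ and $c(z-a)=c(z)$ for all $a\in S$.

\begin{lem}\label{lem:large}
For every finite $S\subseteq F$ there is an $S$-large element in $F$.
\end{lem}

\begin{proof}
The group of maps $x\mapsto ax+b$ is solvable, hence amenable.
So it preserves a finitely additive probability measure $m$ defined on all subsets of $F$. Finite sets have measure zero.
For bounded functions put $\langle f,g\rangle=\int f\bar g\,dm$.
View characters $\chi,\psi$ of $V$ as functions on $F$ (the value at $0$ is irrelevant), and set $\chi_h(x)=\chi(x+h)$ and $J(\chi,\psi)=\langle\chi_1,\psi\rangle$.
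By invariance,
\[
 \langle\chi_h,\psi\rangle=\chi(h)\overline{\psi(h)}\,J(\chi,\psi)\quad(h\neq0),\qquad
 \langle\chi_h,\chi_k\rangle=J(\chi,\chi)\quad(h\neq k).
\]
Suppose $\chi\neq\psi$.
Choose distinct $h_1,\ldots,h_n\in T$, and distinct $k_1,\ldots,k_n$ in a coset of $T$ on which $\chi\bar\psi$ takes a value $\zeta\neq1$.
For $f=\frac1n\sum_i(\chi_{h_i}-\chi_{k_i})$ one finds
\[
 \langle f,f\rangle=\frac{2\,(1-J(\chi,\chi))}{n},\qquad\langle f,\psi\rangle=(1-\zeta)J(\chi,\psi).
\]
Letting $n\to\infty$, the Cauchy--Schwarz inequality gives $J(\chi,\psi)=0$.

The $J(\chi,\psi)$ are the Fourier coefficients of the distribution of $(c(x+1),c(x))$ on $V\times V$.
Hence this distribution is invariant under translation by $(t,t)$, for all $t\in V$.
By \eqref{eq:triangle}, each pair $(u,w)$ in its support satisfies $\omega(u-w,u)=0$.
Therefore $\omega(u-w,u+t)=0$ for all $t$, and so $u=w$.
Thus $c(x+1)=c(x)$ outside a null set.
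After a dilation, the same holds for $c(x-a)=c(x)$, for each $a\in S$.
\end{proof}

\subsection{Infinite elements}

Let $\FF$ be an $|F|^+$-saturated elementary extension of the field $F$ equipped with predicates for the cosets of $T$.
Then $c$ extends to a homomorphism $\FF^\times\to V$, and \eqref{eq:triangle} holds in $\FF$.
We call the $F$-large elements of $\FF$ {\sl infinite}. They exist by Lemma~\ref{lem:large} and saturation.
For $x\in\FF\smallsetminus F$ put
\[
 L_x=\bigl\langle\,c(x-a)-c(x-b)\mid a,b\in F\,\bigr\rangle\subseteq V.
\]
Then $L_{ax+b}=L_x$ for $a\in F^\times$ and $b\in F$, and $x$ is infinite if and only if $L_x=0$.

\begin{lem}\label{lem:split}
Let $x\in\FF\smallsetminus F$ and $L=L_x$.
\begin{itemize}
 \item[(i)] There is a finite $S\subseteq F$ such that $c(z-x)-c(z)\in L^\perp$ for all $S$-large $z\in\FF\smallsetminus\{x\}$.
 \item[(ii)] One has $V=L\oplus L^\perp$. If $\pi$ is the projection onto $L$, then $\omega(\pi c(\cdot),\pi c(\cdot))$ is a symbol on $F$.
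\end{itemize}
\end{lem}

\begin{proof}
(i) Choose $S$ so that the differences with $a,b\in S$ generate $L$.
For $a\in S$, relation \eqref{eq:triangle} for the pair $z-a,\ x-a$ gives
\[\omega\bigl(c(x-a)-c(z),\;c(z-x)-c(z)\bigr)=0.\]
Now subtract the relations for $a$ and $b$.

(ii) After multiplying $x$ by an element of $F^\times$, we may assume that $c(-x)=0$.
Then $u(a):=c(a-x)$ lies in $L$ for all $a\in F$.
Take $S$ as in (i).
Given a finite set $B\subseteq F^\times$, Lemma~\ref{lem:large} provides $\lambda\in F^\times$ such that $\lambda b$ is $S$-large for all $b\in B$. Then
\[
 c(\lambda b)\in u(\lambda b)+L^\perp\qquad(b\in B).
\]
Taking $B$ with $c(B)=V$ shows that $V=L+L^\perp$.
The sum is direct because $\omega$ is non-degenerate.

Next, let $y\in F\smallsetminus\{0,1\}$ and take $B=\{1,y\}$, so that $u(\lambda)=\pi c(\lambda)$ and $u(\lambda y)=\pi c(\lambda y)$.
Relation \eqref{eq:triangle} for the pair $\lambda-x,\ \lambda y-x$ becomes
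\[
 \omega\bigl(\pi c(y),\;c(1-y)+c(\lambda)-\pi c(\lambda)\bigr)=0.
\]
The first argument lies in $L$, so we may apply $\pi$ to the second. This gives $\omega(\pi c(y),\pi c(1-y))=0$.
\end{proof}

Recall that a {\sl V-topology} on a field is a non-discrete Hausdorff ring topology such that, for each neighbourhood $U$ of $0$, there is a neighbourhood $U'$ of $0$ for which $xy\in U'$ implies $x\in U$ or $y\in U$.
By a theorem of Kowalsky--D\"urbaum and Fleischer, the V-topologies are the topologies of the non-trivial valuations and absolute values (cf. \cite[Appendix~B]{EP}).

\begin{prop}\label{prop:top}
The radical of an indecomposable finite symbol is open in some V-topology.
\end{prop}

\begin{proof}
Let $R$ be the set of elements of $\FF$ which are not infinite. It contains $F$ and is stable under $x\mapsto ax+b$ for $a,b\in F$.
By Lemma~\ref{lem:split}(ii), $L_x=V$ for all $x\in R\smallsetminus F$.
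By Lemma~\ref{lem:split}(i),
\[
 c(z-x)=c(z)\qquad\text{for all infinite }z\text{ and all }x\in R.
\]
Applying this to $x+a$ and to $ax$, with $a\in F$, shows that $z-x$ and (if $x\neq0$) $z/x$ are infinite.
Hence sums and products of elements of $R$ are never infinite, and $R$ is a subring.

If $z$ and $1/z$ were both infinite, then $-c(z)=c(1/z-1/a)=c(-1)-c(a)$ for all $a\in F^\times$, contradicting $V\neq0$.
So $R$ is a valuation ring of $\FF$ containing $F$. Its maximal ideal is non-zero and equals
\[
 I=\{0\}\cup\{1/z\mid z\text{ infinite}\}=\{\,x\in\FF\mid 1-ax\in\ker c\ \text{ for all }a\in F\,\}.
\]
For finite $S\subseteq F$ put $N_S=\{x\in F\mid 1-ax\in T\text{ for all }a\in S\}$.
The ideal $I$ is the intersection of the sets defined in $\FF$ by the same formulas.
We have $I-I\subseteq I$, $I\cdot I\subseteq I$ and $F\cdot I\subseteq I$, and $xy\in I$ implies $x\in I$ or $y\in I$ for all $x,y\in\FF$.
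By saturation, for each $S$ and each $b\in F$ there is a finite $S'$ such that
\[N_{S'}-N_{S'}\subseteq N_S,\qquad N_{S'}N_{S'}\subseteq N_S,\qquad bN_{S'}\subseteq N_S,\]
and such that $xy\in N_{S'}$ implies $x\in N_S$ or $y\in N_S$.
Moreover, $N_S\neq\{0\}$ and $\bigcap_SN_S=\{0\}$.
Thus the $N_S$ form a basis of neighbourhoods of $0$ for a V-topology.
The subgroup $T$ contains $1-N_{\{1\}}$, so it is open.
\end{proof}


\section{Indecomposable symbols}\label{sec:symbols}

We write $O_v$ and $\m_v$ for the ring and the maximal ideal of a valuation $v$.
We say that $v$ is {\sl compatible} with a symbol with radical $T$ if $1+\m_v\subseteq T$.
In this case $c$ induces a homomorphism $\bar c\colon k^\times\to V$ on the residue field $k$.
This section is devoted to the following classification.

\begin{thm}\label{thm:symbols}
Let $\omega$ be an indecomposable finite symbol on a field $F$.
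Then there is a (possibly trivial) compatible valuation $v$ such that one of the following holds.
\begin{itemize}
 \item[(a)] $v(T)\neq v(F^\times)$.
 \item[(b)] $v(T)=v(F^\times)$, the residue field $k$ is dense in a field $K$ which is $\R$ or a non-archimedean local field, and $\bar c$ extends to a continuous homomorphism $c_K\colon K^\times\to V$ such that $\omega(c_K(\cdot),c_K(\cdot))$ is a symbol on $K$.
\end{itemize}
\end{thm}

\subsection{Residue fields}

\begin{lem}\label{lem:lift}
Let $(E,v)$ be a valued field with residue field $k$, and let $c\colon E^\times\to V$ be a homomorphism which kills $1+\m_v$.
Let $\beta$ be a biadditive form on $V$ with $\beta(c(x),c(-x))=0$ for all $x\in E^\times$.
Then $\beta$ defines a symbol on $E$ via $c$ if and only if it defines a symbol on $k$ via $\bar c$.
\end{lem}

\begin{proof}
Let $x\neq0,1$.
If $v(x)>0$ then $c(1-x)=0$. If $v(1-x)>0$ then $c(x)=0$. If $v(x)<0$ then $c(1-x)=c(-x)$.
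In the remaining case $\bar x\neq0,1$, and $\beta(c(x),c(1-x))=\beta(\bar c(\bar x),\bar c(1-\bar x))$.
\end{proof}

\subsection{Wild symbols}

\begin{lem}\label{lem:wild}
Let $K$ be a field with a non-trivial non-archimedean absolute value, with valuation ring $O$ and maximal ideal $\m$.
Let $\omega$ be a finite symbol on $K$ whose radical $T$ is open and does not contain $1+\m$.
Then the absolute value is discrete and the residue field is finite.
\end{lem}

\begin{proof}
Put $\rho=\inf\{|z|\mid z\in\m,\ 1-z\notin T\}$, so that $0<\rho<1$.
For non-zero $x,y\in\m$, the equality $(1-x)+x(1-y)=1-xy$ gives the classical identity
\[
 \omega(1-x,1-y)=\omega\Bigl(1-xy,\;-x\,\frac{1-y}{1-x}\Bigr).
\]
This yields the first of the following two formulas. Together with the identity, the first yields the second:
\begin{align}
 \omega(1-x,1-y)&=0&&\text{if }|xy|<\rho,\label{eq:w1}\\
 \omega(1-x,1-y)&=\omega(1-xy,-x)&&\text{if }|xy|\max(|x|,|y|)<\rho.\label{eq:w2}
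\end{align}

Suppose that $|K^\times|$ is dense in $\R_{>0}$. Then so is $|T|$.
Let $N>|V|$, and choose $0<\eta<1$ with $\eta^{2N+2}>\rho$.
Pick $z\in\m$ with $1-z\notin T$ and $|z|\eta<\rho$, and pick $w$ with $\omega(1-z,w)\neq0$.
For $1\leq i\leq N$ choose $x_i\in-wT$ with $\eta^{2i}<|x_i|<\eta^{2i-1}$, and put $y_i=z/x_i$.
Then $|x_i|,|y_i|<\eta$, so $\omega(1-x_i,1-y_i)=\omega(1-z,w)\neq0$ by \eqref{eq:w2}.
For $j>i$ we have $|x_jy_i|<|z|\eta<\rho$, so $\omega(1-x_j,1-y_i)=0$ by \eqref{eq:w1}.
Hence the $N$ classes $c(1-x_i)$ are distinct, which is impossible.

So there is a uniformizer $\pi$, and $\rho=|\pi|^n$ with $n\geq1$.
Suppose that the residue field $\kappa$ is infinite.
The formula $\lambda(\bar a)=c(1-\pi^na)$ defines a non-zero additive map $\lambda\colon\kappa\to V$. Let $\Lambda$ be its kernel, and let $\bar T$ be the image of $T\cap O^\times$ in $\kappa^\times$.

We claim that every coset of $\Lambda$ meets every coset of $\bar T$.
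Use an affine-invariant measure on $\kappa$, as in Lemma~\ref{lem:large}.
Let $\chi$ be a character of $\kappa^\times/\bar T$ and $\psi$ a character of $\kappa/\Lambda$.
If $\psi\neq1$, the functions $\psi(t\,\cdot)$, $t\in\kappa^\times$, are orthonormal, and $|\langle\chi,\psi(t\,\cdot)\rangle|$ does not depend on $t$. So $\langle\chi,\psi\rangle=0$ by Bessel's inequality.
Also $\langle\chi,1\rangle=0$ if $\chi\neq1$.
Thus the pair $(x\bar T,x+\Lambda)$ is equidistributed, which proves the claim.

For $x\in O^\times$ we have $\omega(\lambda(\bar x),\,nc(\pi)+c(x))=0$.
By the claim, $c(x)$ takes every value in $c(O^\times)$ as $x$ ranges over the units with a given value of $\lambda(\bar x)$.
Therefore
\[\omega(\lambda(a),c(O^\times))=0\quad\text{and}\quad n\,\omega(\lambda(a),c(\pi))=0\qquad\text{for all }a\in\kappa.\]
By non-degeneracy, $\omega(\lambda(a),c(\pi))\neq0$ for some $a$. Hence $n\geq2$.
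As $(1+\m)/(1+\m^2)$ is infinite, there is a unit $s$ with $1-\pi s\in T$.
Choose a unit $b$ with $\bar s\bar b=a$. Then \eqref{eq:w2} gives the contradiction
\[
 0=\omega(1-\pi s,1-\pi^{n-1}b)=\omega(\lambda(a),c(-\pi s))=\omega(\lambda(a),c(\pi)).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:symbols}}

The intersection of a chain of compatible valuation rings is a compatible valuation ring, since its maximal ideal is the union of the maximal ideals.
So there is a compatible valuation $v$ whose ring is minimal.
Assume that $v(T)=v(F^\times)$.
Then $\bar c\colon k^\times\to V$ is onto.
By Lemma~\ref{lem:lift}, $\omega$ induces a symbol on $k$, and an orthogonal decomposition of this symbol would lift to $F$.
So it is indecomposable, and its radical $\bar T$ is open in a V-topology by Proposition~\ref{prop:top}.
By minimality, $k$ has no non-trivial compatible valuation.

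If a non-trivial valuation has no coarsening of rank one, then the maximal ideals of its non-trivial coarsenings form a basis of neighbourhoods of $0$.
If our topology were of this kind, one of these coarsenings would be compatible.
So it comes from an absolute value.
The map $\bar c$ extends continuously to the completion $K$, where it defines a symbol by density.
In the archimedean case $K=\R$, because $\C^\times$ is connected.
In the non-archimedean case $K$ is a local field by Lemma~\ref{lem:wild}.\qed


\section{The Hasse principle}\label{sec:hasse}

\subsection{$p$-places}

Throughout \S\S~4.1--4.3, $F$ is a field of characteristic $\neq p$ with $F^\times/F^{\times p}$ finite.
For a $p$-place $v$, let $T_v$ be the positive cone if $v$ is an ordering, and put $T_v=(1+p^2\m_v)F^{\times p}$ otherwise.

\begin{lem}\label{lem:places}
\begin{itemize}
 \item[(i)] Every valuation whose value group is not $p$-divisible has a coarsening which is a $p$-place.
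 \item[(ii)] A $p$-place $v$ of residue characteristic $p$ is {\sl $p$-adic}: the convex subgroup generated by $v(p)$ is infinite cyclic, and the residue field is finite.
 \item[(iii)] For every $p$-place $v$, the group $F_v^\times/F_v^{\times p}$ is a non-trivial quotient of $F^\times/T_v$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Gamma$ be the value group.

(i) The convex subgroups $\Delta$ with $\Delta+p\Gamma\neq\Gamma$ form a chain.
Since $\Gamma/p\Gamma$ is finite, their union belongs to the chain. Take the corresponding coarsening.

(ii) Let $\Sigma$ be the interval $(0,v(p)]$ of $\Gamma$, and let $\Delta$ be the convex subgroup it generates.
As $\Gamma/\Delta$ is $p$-divisible, $\Delta\not\subseteq p\Gamma$.
If $v(x)\in\Sigma$ and $1+x=(1+z)^p$, then $z\in\m_v$ and $x\equiv z^p\bmod p\m_v$, so $v(x)\in p\Gamma$.
Hence elements $1+x$ with distinct values $v(x)\in\Sigma\smallsetminus p\Gamma$ are distinct modulo $F^{\times p}$, and $\Sigma\smallsetminus p\Gamma$ is finite.

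If $\Sigma$ were infinite, then for each $\delta\in\Sigma$ we could find $\epsilon\in\Sigma$ with both $\epsilon$ and $|\delta-\epsilon|$ in $p\Gamma$. This would give $\Delta\subseteq p\Gamma$.
So $\Sigma$ is finite, and $\Delta=\Z v(\pi)$ with $v(\pi)\in\Sigma\smallsetminus p\Gamma$.
The elements $1+\pi a$ with distinct residues $\bar a$ are then distinct modulo $F^{\times p}$, so the residue field is finite.

(iii) This is clear for orderings.
For valuations, $T_v\subseteq F_v^{\times p}$ by Hensel's lemma, and $F_v^\times/F_v^{\times p}$ maps onto $\Gamma/p\Gamma\neq0$.
It remains to see that $F^\times\to F_v^\times/F_v^{\times p}$ is onto.
In residue characteristic $\neq p$, this holds because $F_v/F$ is immediate.
In the $p$-adic case, let $k\subseteq k'$ be the residue fields of $F\subseteq F_v$ for the coarsening defined by $\Delta$.
They have characteristic $0$, and $F_v^\times/F_v^{\times p}\simeq k'^\times/k'^{\times p}$.
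Now $k$ is dense in the henselian discretely valued field $k'$, in which $k'^{\times p}$ is open.
\end{proof}

\subsection{Approximation}

By a coarsening of an ordering we mean a coarsening of its natural valuation.
Every place defines a V-topology.
Two distinct places define the same topology if and only if they have a non-trivial common coarsening (cf. \cite[Ch.~2]{EP}).
We shall use the approximation theorem: non-empty open sets for finitely many distinct V-topologies have a common point (cf. \cite[\S~4]{PZ}).

\begin{prop}\label{prop:approx}
If $v_1,\ldots,v_r$ are distinct $p$-places, then $F^\times\to\prod_iF^\times/T_{v_i}$ is onto.
Hence so is $F^\times\to\prod_iF_{v_i}^\times/F_{v_i}^{\times p}$, and $r\leq\dim F^\times/F^{\times p}$.
\end{prop}

\begin{proof}
We use induction on $r$, the case $r=1$ being trivial.
Let $r\geq2$, and let $w$ be the finest common coarsening of the $v_i$.
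No $p$-place is a coarsening of another one, so $w$ differs from each $v_i$.
Thus $w(F^\times)$ is $p$-divisible, and $w(p)=0$ by Lemma~\ref{lem:places}(ii).
It follows that the $v_i$ induce distinct $p$-places $\bar v_i$ on the residue field $k$ of $w$, that $k^\times/k^{\times p}$ is finite, and that the preimage of $T_{\bar v_i}$ in $O_w^\times$ lies in $T_{v_i}$.
Since $F^\times=O_w^\times F^{\times p}$, it suffices to treat $k$. So we may assume that $w$ is trivial.

Now the $v_i$ define at least two distinct topologies.
The inductive hypothesis applies to each set of places with a common topology.
Since $T_{v_i}$ is open in the topology of $v_i$, the approximation theorem finishes the proof.
\end{proof}

\subsection{The Brauer group}

\begin{prop}\label{prop:brauer}
If $F$ contains a primitive $p$-th root of unity, then the map $\rmH^2(F,\F_p)\to\bigoplus_{v\ p\text{-place}}\rmH^2(F_v,\F_p)$ is injective.
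\end{prop}

\begin{proof}
We use the Merkurjev--Suslin theorem \cite{MS}: for every field $E\supseteq F$, each symbol on $E$ with values in an $\F_p$-vector space factors uniquely through the cup product $E^\times\times E^\times\to\rmH^2(E,\F_p)$.

The cup product of $F$ is a finite symbol, hence a sum of indecomposable ones.
These correspond to endomorphisms of $\rmH^2(F,\F_p)$ whose sum is the identity.
Given $\alpha\neq0$ in $\rmH^2(F,\F_p)$, choose an indecomposable summand $\omega$ whose endomorphism does not kill $\alpha$.
If $\omega$ extends to a symbol on a field $E\supseteq F$, then this endomorphism factors through restriction to $E$, and so $\alpha_E\neq0$.

We show that $\omega$ extends to a field $E$ which is a henselization at a valuation whose value group is not $p$-divisible, or, if $p=2$, a real closure.
By Lemma~\ref{lem:places}(i), such an $E$ contains a copy of $F_w$ for some $p$-place $w$. (A real closure contains a henselization at its natural valuation.) So this will prove the proposition.

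Let $v$ be as in Theorem~\ref{thm:symbols}, and note that $pV=0$.
Suppose first that $v(F^\times)$ is not $p$-divisible; this covers case (a).
The extension $E=F_v$ is immediate, so $c$ extends to $E^\times$ with the principal units in its kernel.
By Lemma~\ref{lem:lift} we obtain a symbol on $E$.

Suppose next that $v(F^\times)$ is $p$-divisible, so that we are in case (b).
If $K=\R$, then $|V|=2=p$.
The relations $\omega(x,-x)=0=\omega(x,1-x)$ give $-1\notin T$ and $1+T\subseteq T$.
So $c$ is the sign map of an ordering, and $\omega$ extends to the real closure.

If $K$ is non-archimedean, compose $v$ with the discrete valuation of $k\subseteq K$.
The resulting value group has a convex subgroup $\Z$, so it is not $p$-divisible. Let $E$ be the henselization at this valuation.
On $E$, the coarsening which extends $v$ has value group $v(F^\times)$. Its residue field is an immediate extension of the discretely valued field $k$, and so embeds in $K$.
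Hence $c$ extends to $E^\times$ by $uy^p\mapsto c_K(\bar u)$, for $u$ a unit of this coarsening.
Lemma~\ref{lem:lift} shows again that we obtain a symbol.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hasse}}

The bound on the number of $p$-places is contained in Proposition~\ref{prop:approx}.
Put $G=G_F$, and consider the profinite $G$-space $X=G\sqcup\bigsqcup_vG/D_v$, where $v$ runs over the $p$-places.
Define $C(M)$ by the exact sequence of discrete modules
\[
 0\longrightarrow M\longrightarrow\Map(X,M)\longrightarrow C(M)\longrightarrow0,
\]
where $\Map$ denotes continuous maps.
The functor $C$ is exact and commutes with direct limits.
By Shapiro's lemma, $\rmH^n(G,\Map(X,M))=\bigoplus_v\rmH^n(F_v,M)$ for $n\geq1$.
So it suffices to prove that $\rmH^n(G,C(M))=0$ for all $n\geq1$.

Let $L/F$ be a finite separable extension containing $\mu_p$, and put $U=G_L$.
If an ordered abelian group has finite index in another one, then their convex subgroups correspond, and one group is $p$-divisible if and only if the other is.
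Hence the $p$-places of $L$ are exactly the prolongations of the $p$-places of $F$.
So $X$ is the union of one orbit $U/D_w$ for each $p$-place $w$ of $L$, and of finitely many free $U$-orbits.
We get an exact sequence
\begin{multline*}
 \rmH^1(L,\F_p)\to\bigoplus_w\rmH^1(L_w,\F_p)\to\rmH^1(U,C(\F_p))\\
 \to\rmH^2(L,\F_p)\to\bigoplus_w\rmH^2(L_w,\F_p).
\end{multline*}
The first map is onto by Kummer theory and Proposition~\ref{prop:approx}. The last one is injective by Proposition~\ref{prop:brauer}.
Therefore $\rmH^1(U,C(\F_p))=0$.

A Sylow pro-$p$ subgroup $P$ of $G$ is a filtered intersection of such subgroups $U$, so $\rmH^1(P,C(\F_p))=0$.
Since $\F_p$ is the only simple discrete $\F_p[P]$-module, $C(\F_p)$ is an injective discrete $\F_p[P]$-module.
Thus $\rmH^n(P,C(\F_p))=0$ for all $n\geq1$.
By d\'evissage and direct limits, $\rmH^n(P,C(M))=0$ for every $p$-primary $M$.
Restriction from $G$ to $P$ is injective, and the theorem follows.\qed

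\subsection{Consequences}

We recall a fact of ramification theory (cf. \cite[Ch.~5]{EP}, \cite[\S\S~5--6]{Ef25}).
Let $v$ be a valuation with residue field $k$ of characteristic $\neq p$ and value group $\Gamma$, and put $m=\dim\Gamma/p\Gamma$.
The inertia group is an extension of $\Z_p^m$ by a normal subgroup of order prime to $p$.
A Sylow pro-$p$ subgroup of $D_v$ is $\Z_p^m\rtimes P$, where $P$ is a Sylow pro-$p$ subgroup of $G_k$, acting via the cyclotomic character.

If instead $v$ is a $p$-adic $p$-place, then $D_v$ is an extension of $G_K$ by a normal subgroup of order prime to $p$, where $K/\Q_p$ is finite.

\begin{proof}[Proof of Corollary~\ref{cor:cd}]
(i) One has $\cd_p\leq1$ in characteristic $p$.
For a $p$-small field $F$ put $\delta(F)=\dim F^\times/F^{\times p}$. Let $F'=F$ if $p$ is odd, and $F'=F(\sqrt{-1})$ if $p=2$.
We prove $\cd_pF'\leq\delta(F)+1$ by induction on $\delta(F)$.

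By Theorem~\ref{thm:hasse} for $F'$, it suffices to bound $\cd_p(F_v)'$ for the $p$-places $v$ of $F$ which are valuations.
If $v$ is $p$-adic, this dimension is $2\leq\delta(F)+1$.
Otherwise the residue field $k$ is $p$-small, because its finite separable extensions are residue fields of finite separable extensions of $F$. Moreover $m\geq1$ and $m+\delta(k)\leq\delta(F)$.
Hence
\[\cd_p(F_v)'\leq m+\cd_pk'\leq m+\delta(k)+1\leq\delta(F)+1.\]
Finally, $\delta(F)=\dim\rmH^1(G_F,\mu_p)\leq d$.

For sharpness, let $\Z_2$ act on $\Z_3$ by inversion.
The group $\Z_3\rtimes\Z_2$ is projective, so it is $G_k$ for some $k\supseteq\C$.
A henselian field with residue field $k$ and value group $\Z_{(3)}^d$ has absolute Galois group $\Z_3^d\times(\Z_3\rtimes\Z_2)$.
For $d\geq2$ this group is generated by $d$ elements, and its cohomological dimension is $d+1$.

(ii) If $G_F$ is not projective, then $\cd_pD_v\geq2$ for some prime $p$ and some $p$-place $v$.
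An ordering gives an involution.
If the residue characteristic is not $p$, then $D_v\supseteq\Z_p^m\rtimes P$, where $m\geq2$, or $m=1$ and $P\neq1$. This gives an involution or a subgroup $\Z_p\rtimes\Z_p$.
If $v$ is $p$-adic, the Sylow subgroups of $D_v$ at a prime $\ell\neq p$ contain $\Z_\ell\rtimes\Z_\ell$.
\end{proof}

\begin{prop}\label{prop:prop}
The finitely generated pro-$p$ absolute Galois groups are exactly the pro-$p$ groups of tame elementary type.
\end{prop}

\begin{proof}
The building blocks are pro-$p$ absolute Galois groups, with $\theta$ the cyclotomic character, and the two operations preserve this property (cf. \cite[\S\S~3 and~7]{Ef25}).

Conversely, let $G=G_F$ be a finitely generated pro-$p$ group.
If $\chr F=p$, then $G$ is free.
Otherwise $\mu_p\subseteq F$, and we orient $G$ by the cyclotomic character.
By Theorem~\ref{thm:hasse} for $n=1$, we can choose a finitely generated free pro-$p$ group $\Phi$ and a map $\Phi\to G$ such that the induced map to $G$ from the free pro-$p$ product of $\Phi$ and the $D_v$ is bijective on $\rmH^1(-,\F_p)$.
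It is injective on $\rmH^2(-,\F_p)$ by Theorem~\ref{thm:hasse}, and hence it is an isomorphism (cf. \cite[Prop.~1.6.15]{NSW}).

No $p$-place is $p$-adic, since the absolute Galois group of a $p$-adic field is not pro-$p$.
So each $D_v$ is $\Z/2$, or $\Z_p(\theta)^m\rtimes G_k$ with $m\geq1$.
In the second case $G_k$ has fewer generators than $G$, and we conclude by induction.
\end{proof}

\begin{rem}\label{rem:efrat}
Propositions~\ref{prop:approx} and~\ref{prop:brauer} apply to every field $F$ which contains a primitive $p$-th root of unity and has $G_F(p)$ finitely generated.
The argument just given then shows that $G_F(p)$ is the free pro-$p$ product of a free pro-$p$ group and of the groups $G_{F_v}(p)$, as predicted in \cite[Conj.~1.1]{Ef25}.
\end{rem}


\section{Prosolvable absolute Galois groups}\label{sec:solv}

The main step towards Theorem~\ref{thm:solv} is the following statement, which needs no finiteness hypothesis.

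\begin{prop}\label{prop:oneprime}
Let $k$ be a field with no non-trivial henselian valuation, and suppose that $G_k$ is prosolvable.
Then there is a prime $p$ such that $D_v$ is a pro-$p$ group for every place $v$ of $k$.
\end{prop}

\subsection{Independent places}

\begin{lem}\label{lem:krasner}
Let $v$ be a place of a field $L$.
There is a closed subgroup $D$ of $G_L$, containing $D_v$, with the following property.
For every finite $D$-set $\Omega$ there is a non-empty $v$-open set of monic separable polynomials over $L$ of degree $|\Omega|$, each of whose Galois groups contains, as a permutation group, a copy of the image of $D$ in $\Sym(\Omega)$.
\end{lem}

\begin{proof}
We may replace $v$ by a non-trivial coarsening.
If $v$ has rank one, or is an archimedean ordering, then $L$ is dense in $F_v$, the henselization or real closure of $L$, and $D=D_v$ works by continuity of roots.

There remains the case of a valuation with no coarsening of rank one.
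Prolong it to the separable closure.
Let $D$ be the closure of $\bigcup_wD_w$, where $w$ runs over the non-trivial coarsenings.
Realize $\Omega$ as the set of roots of a monic separable polynomial $f$ over the fixed field of $D$.
If $w$ is coarse enough, then $D_w$ and $D$ have the same image in $\Sym(\Omega)$, and the roots of $f$ are $w$-integral with distinct residues.
The coefficients of $f$ lie in the henselization $L_w$, which has the same residue field as $L$.
So the monic $g\in L[X]$ with the same reduction as $f$ form a non-empty open set.
Reduction identifies the roots of such a $g$ with $\Omega$, as $D_w$-sets.
\end{proof}

\begin{lem}\label{lem:twoprimes}
Let $G_L$ be prosolvable, and let $v_1,v_2$ be places of $L$ with distinct topologies.
If a prime $p$ divides $|D_{v_1}|$ and a prime $q$ divides $|D_{v_2}|$, then $p=q$.
\end{lem}

\begin{proof}
Suppose that $p\neq q$. We may assume that $q$ is odd.
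Then $q^\infty$ divides $|D_{v_2}|$, by the Artin--Schreier theorem.
Let $D_i\supseteq D_{v_i}$ be as in Lemma~\ref{lem:krasner}.
By Hall's theorem, $D_1$ has an open subgroup whose index $N>1$ is a power of $p$, and $D_2$ has an open subgroup of index $q^b>qN$.
Choose $r$ with $0<r<N$ such that $N$ divides $n=q^b+r$.

By Lemma~\ref{lem:krasner} and the approximation theorem, some polynomial over $L$ has a solvable Galois group $H\subseteq\Sym(n)$ which contains
\begin{itemize}
 \item a subgroup $H_1$ all of whose orbits have size $N$, and
 \item a subgroup $H_2$ with one orbit $\Sigma$ of size $q^b$ and $r$ fixed points.
\end{itemize}
All $H$-orbits have size divisible by $N>r$, so $H$ is transitive.

Take a system of maximal proper blocks, of size $s\geq1$.
A block containing a fixed point of $H_2$ is $H_2$-stable. It cannot contain $\Sigma$, as $q^b>n/2$, so it is disjoint from $\Sigma$.
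Hence $s$ divides both $q^b$ and $r$.
The action of $H$ on the blocks is primitive and solvable, so it is an affine action over a prime field.
Since $p$ divides $n/s$, this field is $\F_p$, and $n/s=p^a$.

The blocks fixed by $H_2$ are the $r/s$ blocks outside $\Sigma$. They form an affine subspace, so $r/s$ is a power of $p$.
As $p^a-r/s=q^b/s$ is prime to $p$, we get $r=s$.
So $q^e+1=p^a$, where $q^e=q^b/r>q$.
This forces $p=2$.
But $q^e+1\equiv2\bmod4$ if $e$ is even, and $(q^e+1)/(q+1)$ is odd and greater than $1$ if $e\geq3$ is odd. Both cases are impossible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:oneprime}}

We prolong valuations to the separable closure of $k$, and write $I_w$ for inertia groups.
If $w'$ is coarser than $w$, then $I_{w'}\subseteq I_w\subseteq D_w\subseteq D_{w'}$.
Call a profinite group {\sl primary} if it is pro-$\ell$ for some prime $\ell$.

We claim that every non-trivial valuation $w$ has a proper coarsening $w'$ such that $D_w/I_{w'}$ is primary.
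As $w$ is not henselian on $k$, there is a finite extension $E\neq k$ of $k$ inside $k_w$.
The valuation $w|_k$ has a prolongation to $E$ different from $w|_E$, and the two are incomparable.
Let $w'$ be the coarsening of $w$ which restricts on $E$ to their finest common coarsening, and let $L$ be the residue field of $w'|_E$.

The group $G_L$ is open in $D_{w'}/I_{w'}$, so it is prosolvable.
The two prolongations induce independent non-trivial valuations on $L$.
Their decomposition groups are $D_w/I_{w'}$ and an open subgroup of a conjugate of $D_w/I_{w'}$.
If two primes divided $|D_w/I_{w'}|$, one of them would be odd. It would occur with infinite exponent, and so it would divide the order of the second decomposition group too.
This contradicts Lemma~\ref{lem:twoprimes}, and proves the claim.

Now let $v$ be a non-trivial valuation.
The coarsenings $w_\alpha$ of $v$ for which $D_v/I_{w_\alpha}$ is primary form a non-empty chain.
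Let $w$ be the valuation with ring $\bigcup_\alpha O_{w_\alpha}$.
Then $I_w=\bigcap_\alpha I_{w_\alpha}$, so $D_v/I_w$ is primary.
If $w$ were non-trivial, the claim would give a strictly coarser member of the chain.
Hence $w$ is trivial, and $D_v$ is primary.
The decomposition group of an ordering is primary as well.

Finally, take two distinct places with non-trivial decomposition groups.
If their topologies differ, the two primes agree by Lemma~\ref{lem:twoprimes}.
Otherwise, both groups lie, up to conjugacy, in the decomposition group of a non-trivial common coarsening, which is primary.\qed

\subsection{Proof of Theorem~\ref{thm:solv}}

The intersection of a chain of henselian valuation rings is henselian, so $F$ has a minimal one.
Its residue field $k$ has no non-trivial henselian valuation, and $G=G_k$ is a quotient of $G_F$.
Let $p$ be as in Proposition~\ref{prop:oneprime}.

For $\ell\neq\chr k$, the decomposition group of an $\ell$-place has order divisible by $\ell$.
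So there are no $\ell$-places if $\ell\neq p$, and Theorem~\ref{thm:hasse} gives $\cd_\ell G\leq1$. This inequality also holds for $\ell=\chr k$.
Let $D_1,\ldots,D_r$ be the decomposition groups of the $p$-places, with $r=0$ if $p=\chr k$.
They are pro-$p$ groups, and they are finitely generated by Lemma~\ref{lem:places}(iii).
By Proposition~\ref{prop:prop}, they are of tame elementary type.
For {\sl every} finite $G$-module $M$, the map
\begin{equation}\label{eq:MV}
 \rmH^n(G,M)\longrightarrow\bigoplus_i\rmH^n(D_i,M)
\end{equation}
is now surjective for $n=1$ and injective for $n=2$.

Let $E\to\bar E$ be an epimorphism of finite groups with kernel $N$. Let $\varphi\colon G\to\bar E$ be a homomorphism, and let $\varphi_i\colon D_i\to E$ be lifts of $\varphi|_{D_i}$.
We claim that $\varphi$ has a lift $\psi\colon G\to E$ such that each $\psi|_{D_i}$ is $N$-conjugate to $\varphi_i$.
We use induction on $|N|$. By lifting in two steps, we may assume that $N$ is a minimal normal subgroup of $E$.

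If $N$ is abelian, the claim follows from \eqref{eq:MV}.
Otherwise, let $P$ be a non-trivial Sylow subgroup of $N$, taken for the prime $p$ if $p$ divides $|N|$.
In either case the number of $N$-conjugates of $P$ is prime to $p$, so the $p$-group $\varphi_i(D_i)$ normalizes one of them.
After conjugating the $\varphi_i$ by elements of $N$, they all take values in the normalizer $N_E(P)$.
By the Frattini argument, $N_E(P)\to\bar E$ is onto. Its kernel is smaller than $N$, and the inductive hypothesis applies.

Let $\Pi$ be the group \eqref{eq:freeprod}.
The inclusions of the $D_i$, together with $d$ generators of $G$, define an epimorphism $\Pi\to G$, with kernel $R$, say.
For each open normal subgroup $W$ of $\Pi$, the claim shows that $G\to\Pi/WR$ lifts to $\Pi/W$.
The set of such lifts is finite, because $G$ is finitely generated.
An element of the inverse limit of these sets is a section of $\Pi\to G$.

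For the converse, the $D_i$ and $\hat F_d$ are absolute Galois groups.
The class of absolute Galois groups is closed under finite free profinite products \cite{Ko02,melnikov} and under closed subgroups.\qed

\subsection{Proof of Corollary~\ref{cor:fp}}

The subgroup in question is $G=G_F$ for a field $F$ as in Theorem~\ref{thm:solv}. Let $u$ be the henselian valuation constructed above, and $k$ its residue field.
By a theorem of A.~Lubotzky \cite{lubotzky}, a finitely generated profinite group $G$ is finitely presented if there is a constant $C$ such that $\dim\rmH^2(G,M)\leq C\dim M$ for all primes $\ell$ and all finite $\F_\ell[G]$-modules $M$.

We may assume that $\ell\neq\chr F$.
Let $w$ be the finest coarsening of $u$ whose residue field $E$ has characteristic $\neq\ell$.
Its inertia group is an extension of $\Z_\ell^m$ by a group of order prime to $\ell$, where $m\leq\dim F^\times/F^{\times\ell}\leq d$.
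The quotient $G_E$ of $G$ is generated by $d$ elements.
So the Hochschild--Serre spectral sequence gives
\[
 \dim\rmH^2(G,M)\leq\dim\rmH^2(E,M^{I_w})+2d^2\dim M.
\]

If $w=u$, then $E=k$. By \eqref{eq:MV}, the first term is at most $\sum_i\dim\rmH^2(D_i,\F_p)\cdot\dim M$, and this sum is finite and independent of $\ell$.

If $w\neq u$, then $E$ has a non-trivial henselian valuation all of whose non-trivial coarsenings have residue characteristic $\ell$. In particular $E$ has no orderings.
By F.K.~Schmidt's theorem, a valuation independent of this one has a separably closed henselization (cf. \cite[\S~4.4]{EP}), and so it is not an $\ell$-place.
Thus all $\ell$-places of $E$ are $\ell$-adic, and there are at most $d$ of them.
By Theorem~\ref{thm:hasse} and local duality, the first term is at most $d\dim M$.\qed


\section{Beyond prosolvable groups}\label{sec:beyond}

For an arbitrary $p$-small field, Theorem~\ref{thm:hasse} and the abelian step of \S~5.3 show that a finite embedding problem whose kernel is a $p$-group is weakly solvable as soon as it is so at the $p$-places. Moreover, the local solutions may be prescribed up to conjugacy.

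For non-solvable kernels, our Frattini argument needs all the local groups to be pro-$p$ for the same prime.
In general one meets a Grunwald problem for non-abelian simple groups, which the methods of this paper do not solve.
We therefore leave open the following.

\begin{question}
Is every finitely generated absolute Galois group finitely presented?
\end{question}


\end{document}
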